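\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lo}{\underline}
\newcommand{\hi}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Accelerating fronts with white noise potential]{Accelerating fronts of the Fisher--KPP equation and of rough super-Brownian motion in 2D and 3D with white noise potential}
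\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast solutions of the Fisher--KPP equation
\[
\partial_t u(t,x)=\Delta u(t,x)+\xi(x)u(t,x)-u(t,x)^2,\qquad t>0,\ x\in\R^d,
\]
spread when $\xi$ is spatial white noise and $d\in\{2,3\}$. The front accelerates. Starting from compactly supported data, the region invaded at time $t$ is asymptotically a Euclidean ball of radius $v_d\,t(\log t)^{1/(4-d)}$, where $v_d$ is explicit in terms of the Gagliardo--Nirenberg constant. Behind the front the solution approaches the unique positive equilibrium, and ahead of it we find the exact exponential decay profile. We then construct rough super-Brownian motion in dimension three. In both dimensions we prove that, on survival, its support fills the same ball, and we compute the growth rate of its mass throughout that ball. The tools are the tails of the top eigenvalue of the \emph{Anderson Hamiltonian} and a Harnack inequality with the sharp Gaussian constant.

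\vspace{.4cm}
\noindent{\it Keywords:} Fisher--KPP equation, Anderson Hamiltonian, rough super-Brownian motion, shape theorem.

\noindent{\it AMS 2020 subject classification:} Primary 60H15; Secondary 35K57, 60J68, 60K37.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Fisher--KPP equation
\begin{equation}\label{eq:KPP}
\begin{cases}
\partial_t u(t,x)=\Delta u(t,x)+\xi(x)u(t,x)-u(t,x)^2, & t>0,\ x\in\R^d,\\
u(0,x)=u_0(x)\ge 0, & x\in\R^d,
\end{cases}
\end{equation}
in dimension $d\in\{2,3\}$, where the growth rate $\xi$ is a white noise that does not depend on time. The equation models a population that diffuses, competes for resources, and reproduces in a habitat with very short correlation length. The basic question is how large a region the population occupies at time $t$.

For a constant growth rate $a>0$ the front moves at speed $2\sqrt a$ \cite{Fis37,KPP37}. For bounded stationary ergodic growth rates there is again a finite spreading speed, described by a variational formula \cite{GF79,LS05,BN12}. In one dimension the fluctuations of the front have also been analysed \cite{CD20,DS22}. These results need bounded coefficients. For unbounded ones, Ortgiese and Roberts \cite{OR16} showed that a branching random walk on $\Z^d$ with Pareto branching rates spreads by jumping between exceptional sites.

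White noise is unbounded, and it is not a function. The product $\xi u$ requires an infinite renormalization, which was carried out for the linearization of \eqref{eq:KPP}, the parabolic Anderson model (PAM), in \cite{HL15,HL18}. The Anderson Hamiltonian $\Delta+\xi$ on bounded domains is constructed in \cite{Lab19,CvZ21,MvZ22}, and the growth of its top eigenvalue with the domain is known \cite{CvZ21,HsL23}. K\"onig, Perkowski and van Zuijlen \cite{KPvZ22} deduced the growth of the total mass of the planar PAM. Ghosal and Yi \cite{GY23} located the tall peaks of the PAM in $d=2,3$ and computed their macroscopic Hausdorff dimension. None of these works treats front propagation. A Fisher--KPP equation with white noise selection appears in \cite{KR23}, but on a torus and with a different reaction term.

We need some notation. Let $\kappa_d$ be the best constant in the inequality $\|f\|_{L^4}\le\kappa_d\|\nabla f\|_{L^2}^{d/4}\|f\|_{L^2}^{1-d/4}$ on $\R^d$, and set
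\begin{equation}\label{eq:aR}
\fc_d:=\frac{8}{d^{d/2}(4-d)^{2-d/2}\kappa_d^4},\qquad
a(t):=\Big(\frac{d\log t}{\fc_d}\Big)^{\frac{2}{4-d}},\qquad
R(t):=t\sqrt{a(t)}.
\end{equation}
Thus $R(t)=\kappa_2^2\,t\sqrt{\log t}$ for $d=2$, and $R(t)=\frac18 3^{5/2}\kappa_3^4\,t\log t$ for $d=3$. Define also
\[
J(\varrho):=\begin{cases}0,&0\le\varrho\le1,\\ \varrho-1,&1\le\varrho\le2,\\ \varrho^2/4,&\varrho\ge2.\end{cases}
\]
Solutions of \eqref{eq:KPP} are nonnegative weak solutions for the renormalized operator (Definition~\ref{def:sol}). No growth condition at infinity is imposed. Our first result identifies the front.

\begin{theorem}[\bf Accelerating Front of the Fisher--KPP Equation]\label{thm:front}
Almost surely the following hold. Equation \eqref{eq:KPP} has a unique solution for every locally bounded $u_0\ge0$, and it has a unique strictly positive time-independent solution $u_*$. Suppose that $u_0$ is bounded, compactly supported and not almost everywhere zero. Then for every $M>0$, as $t\to\infty$,
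\begin{equation}\label{eq:level}
R(t)^{-1}\{x:u(t,x)\ge M\}\longrightarrow\{y:|y|\le1\}\quad\text{in Hausdorff distance},
\end{equation}
and
\begin{equation}\label{eq:L1}
R(t)^{-d}\int_{\R^d}\big|u(t,x)-u_*(x)\1_{\{|x|\le R(t)\}}\big|\,dx\longrightarrow0 .
\end{equation}
In addition, locally uniformly in $y\in\R^d$,
\begin{equation}\label{eq:profile}
\frac{\log u(t,R(t)y)}{t\,a(t)}\longrightarrow -J(|y|).
\end{equation}
\end{theorem}

The number $a(t)$ is, to leading order, the top eigenvalue of $\Delta+\xi$ in the invaded region. The mean speed $\sqrt{a(t)}$ is therefore exactly half of the classical speed for that growth rate. To our knowledge, not even the order of the front position for \eqref{eq:KPP} was known.

Equation \eqref{eq:KPP} is also the log-Laplace equation of \emph{rough super-Brownian motion}. Write $U_tu_0$ for its solution at time $t$. Given $\xi$, rough super-Brownian motion is the measure-valued Markov process $X$, with law $\bP$, such that
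\begin{equation}\label{eq:Laplace}
\bE\big[e^{-\la X_t,f\ra}\big]=e^{-\la X_0,U_tf\ra},\qquad 0\le f\in C_c(\R^d).
\end{equation}
Other values of the branching constant amount to rescaling the mass. Perkowski and Rosati \cite{PR21} obtained this process for $d\le2$ as a scaling limit of branching random walks in a random environment. They proved that with positive probability its local mass grows faster than any exponential. Jin and Perkowski \cite{JP23} proved that it has compact support in $d=2$, and noted that three-dimensional white noise would need further technical work. Our second result covers $d=3$ and gives the exact growth of the support and of the mass.

\begin{theorem}[\bf Shape Theorem for Rough Super-Brownian Motion]\label{thm:sbm}
Let $d\in\{2,3\}$. For almost every $\xi$ there is a Markov process on the compactly supported finite measures on $\R^d$ whose transition function is given by \eqref{eq:Laplace}. For deterministic $X_0\ne0$, the survival event $S:=\{X_n\neq0\text{ for all }n\in\N\}$ has probability $1-e^{-\la X_0,u_*\ra}>0$. Let $\ep\in(0,1)$. Then $\bP$-a.s., for all large $t$,
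\begin{equation}\label{eq:range}
\supp X_s\subset B\big(0,(1+\ep)R(t)\big)\quad\text{for all rational }s\in[0,t].
\end{equation}
Moreover, $\bP$-a.s.\ on $S$, as $n\to\infty$ through the integers,
\begin{equation}\label{eq:mass}
\sup_{|x|\le(1-\ep)R(n)}\left|\frac{\log X_n(B(x,1))}{n\,a(n)}-\Big(1-\frac{|x|}{R(n)}\Big)\right|\longrightarrow0,
\qquad
\frac{\log X_n(\R^d)}{n\,a(n)}\longrightarrow1 .
\end{equation}
In particular, $R(n)^{-1}\supp X_n$ converges to the closed unit ball on $S$.
\end{theorem}

We use only the finite-dimensional distributions of $X$. For any right-continuous version, \eqref{eq:range} extends to all real $s$. Path regularity and particle approximations in $d=3$ are not addressed here.

\subsection{Proof Ideas}
The method comes from Ghosal and Yi \cite{GY23}, who build on \cite{KPvZ22}. Since the moments of the PAM blow up, they argue for a fixed environment. A Girsanov transform replaces the singular potential by a uniformly elliptic problem. The size of the solution is then read off from the top eigenvalues of nearby boxes, and independence shows that the boxes with a high eigenvalue form a \emph{thick} set. In \cite{GY23} thickness gives a lower bound on a fractal dimension. Here it gives the population a high box to aim for near every target.

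Reaching a box at distance $\ell$ in time $\tau$ reduces the density by a factor of about $e^{-\ell^2/4\tau}$. If the box has eigenvalue $a$, this loss is recovered in time $\ell^2/(4a\tau)$. The sum $\tau+\ell^2/(4a\tau)$ has minimum $\ell/\sqrt a$, which explains \eqref{eq:aR}. Similar strategies of travelling and then waiting occur in \cite{Szn98,OR16}. The travel cost has the same order as the gain. Heat kernel bounds with non-optimal constants, which are enough in \cite{GY23,KPvZ22}, therefore cannot identify the speed. The proof has three steps.

\textbf{Step 1.} In Section~\ref{sec:spec} we show that boxes with eigenvalue close to $a(t)$ are thick, while boxes with eigenvalue above $\eta a(t)$ do not cluster. In Section~\ref{sec:local} we obtain local bounds that hold for all solutions at once.

\textbf{Step 2.} We compute the travel cost from both sides. Section~\ref{sec:harnack} proves a Harnack inequality with the constant $1/4$ of the heat equation \cite{LY86}, by running Moser's logarithmic estimate \cite{Mos64} with a moving weight. Averaging over paths makes the contribution of the noise negligible. The opposite bound, in Section~\ref{sec:bounds}, uses an exponential weight as in \cite{Agm82,Dav87}, chosen to be constant on the high boxes.

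\textbf{Step 3.} These bounds are uniform in the starting point and in the size of the initial data. They give Theorem~\ref{thm:front} in Section~\ref{sec:front} and, through \eqref{eq:Laplace}, Theorem~\ref{thm:sbm} in Section~\ref{sec:sbm}.

\section{Spectrum of the Anderson Hamiltonian}\label{sec:spec}

This section states the two results about white noise that we import, and derives from them the geometry of the high boxes. For $z\in\Z^d$ and $n\in\N$ put $Q_z^n:=z+(-n,n)^d$ and $Q_z:=Q_z^1$. Let $\xi_\ep$ be the convolution of $\xi$ with a smooth, even, compactly supported mollifier at scale $\ep$.

The first result is the construction of Matsuda and van Zuijlen \cite{MvZ22}, applied to white noise. It is the quadratic form counterpart of the Girsanov transform in \cite{KPvZ22,GY23}.

\begin{proposition}[\bf Local form of the operator, \cite{MvZ22}]\label{prop:form}
There are constants $c_\ep\in\R$ and $\alpha\in(0,1)$ with the following properties.
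\begin{enumerate}
\item For every bounded open $D$, the Dirichlet operators $\Delta+\xi_\ep-c_\ep$ on $L^2(D)$ converge in probability, in the norm resolvent sense, to a self-adjoint operator $H_D$ with compact resolvent.
\item Almost surely, on each cube $Q=Q_z^n$ there are a function $W$ with $\|W\|_{C^\alpha(Q)}\le1$, a bounded vector field $b$ and a bounded function $q$ such that, for every open $D\subset Q$, the form of $-H_D$ has domain $e^WH_0^1(D)$ and equals
\begin{equation}\label{eq:form}
\cE(e^Wg,e^Wh)=\int e^{2W}\nabla g\cdot\nabla h+b\cdot\nabla(gh)+q\,gh .
\end{equation}
\item On $Q_z^3$ these can be chosen so that $K_z:=1+\|b\|_\infty+\|q\|_\infty$ is a random variable with $\sup_z\E K_z^p<\infty$ for every $p<\infty$.
\end{enumerate}
\end{proposition}

In \cite{MvZ22} the last two terms of \eqref{eq:form} are written as $\la Y,gh\ra$ for a distribution $Y$ of regularity $-1+\alpha$. We have put $q=(1-\Delta)^{-1}Y$ and $b=\nabla q$. The function $W$ is the part of a random field above a random frequency, chosen large enough that its norm is at most one. This frequency and the norm of $Y$ have all moments. Uniformity in $z$ follows by shifting the noise.

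Write $K(x):=K_z$ for $x\in z+[-\frac12,\frac12)^d$. The forms on different cubes are consistent, since they describe the same operators. Hence $\cE(u,h)$ is defined whenever $u$ belongs locally to the form domain and $h$ is a compactly supported element of it. For compactly supported Lipschitz $g$, \eqref{eq:form} gives
\begin{equation}\label{eq:ibp}
\cE(u,g^2u)=\cE(gu,gu)-\int|\nabla g|^2u^2 .
\end{equation}

For a cube $D$, let $\lambda(D)$ be the top eigenvalue of $H_D$. Let $\varphi_D$ be the corresponding eigenfunction, normalized by $\max\varphi_D=1$ and extended by zero. It is continuous and strictly positive in $D$ (Appendix~\ref{app}). The eigenvalue $\lambda(D)$ increases with $D$. Put $\Lambda_z:=\lambda(Q_z)$. By Proposition~\ref{prop:form}(1), the $\Lambda_z$ are identically distributed, and those indexed by one coset of $3\Z^d$ are independent.

Choose smooth $\theta_z$ supported in $Q_z$ with $\sum\theta_z^2=1$ and $\sum|\nabla\theta_z|^2\le C_0$. Summing \eqref{eq:ibp} over $g=\theta_z$ gives the IMS localization bound: for compactly supported $F$ in the form domain,
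\begin{equation}\label{eq:IMS}
-\cE(F,F)\le\int\Lambda(x)F(x)^2dx,\qquad\Lambda(x):=C_0+\max\{\Lambda_z:x\in Q_z\}.
\end{equation}

The second result is the fixed-box case of \cite[Theorem~2]{HsL23}; for $d=2$ see also \cite{CvZ21}. A finite change of the constants $c_\ep$ does not affect it.

\begin{proposition}[\bf Tail of the top eigenvalue, \cite{HsL23}]\label{prop:tail}
As $s\to\infty$, $\log\P(\Lambda_0>s)\sim-\fc_d\,s^{2-d/2}$.
\end{proposition}

Put $L_t:=t(\log t)^2$, so that $R(t)=o(L_t)$. When $t$ is fixed we abbreviate $a=a(t)$ and $R=R(t)$.

\begin{lemma}[\bf Geometry of the high boxes]\label{lem:geom}
Let $\eta\in(0,1)$. There are $\delta\in(0,1)$ and $N\in\N$, depending only on $\eta$, such that for every $\ell\ge1$, almost surely, for all large $t$:
\begin{enumerate}
\item[(i)] $\Lambda_z\le(1+\eta)a$ whenever $|z|\le L_t$.
\item[(ii)] Every $x\in B(0,L_t)$ lies within distance $t^{1-\delta}$ of some $z$ with $\Lambda_z\ge(1-\eta)a$.
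\item[(iii)] A ball of radius $\ell$ centred in $B(0,L_t)$ meets at most $N$ cubes $Q_z$ with $\Lambda_z>\eta a$.
\item[(iv)] $K\le t^\eta$ on $B(0,L_t)$, and $\int_{B(0,t)}K^{16}\le t^d(\log t)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:tail}, for each $\theta>0$,
\[
\P(\Lambda_0>\theta a)=t^{-d\theta^{(4-d)/2}+o(1)} .
\]
Since $a(2t)/a(t)\to1$, it suffices to apply the Borel--Cantelli lemma along $t=2^j$, with slightly better constants. A union bound over $t^{d+o(1)}$ sites proves (i).

For (ii), choose $\delta$ with $1-2\delta>(1-\eta)^{(4-d)/2}$. A ball of radius $t^{1-\delta}/2$ contains at least $ct^{d(1-\delta)}$ points of $3\Z^d$. By independence, the probability that $\Lambda_z<(1-\eta)a$ at all of them is at most $\exp(-ct^{d\delta})$. Now sum over balls centred on $\Z^d$.

For (iii), fix an integer $k>2/\eta$ and let $N=3^dk$. Among any $N$ sites there are $k$ in one coset of $3\Z^d$. So (iii) fails with probability at most $C_\ell\,t^{d-kd\eta+o(1)}$.

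Both parts of (iv) follow from Markov's inequality and Proposition~\ref{prop:form}(3). For the second part the failure probability at $t=2^j$ is $O(j^{-2})$.
\end{proof}

From now on we fix a realization for which the lemma holds for all rational $\eta$ and all integers $\ell$. The meaning of ``large $t$'' may depend on this realization and on the parameters fixed in a statement, but never on the solutions that the statement quantifies over.

\section{Local Estimates and Construction of Solutions}\label{sec:local}

The substitution $u=e^Ww$ turns \eqref{eq:KPP} into a uniformly parabolic equation. We use this to bound solutions from above, to bound their growth from below, and to construct them.

\begin{definition}\label{def:sol}
Let $O\subset\R^d$ be open. A \emph{subsolution} in $O$ on $[0,T]$ is a locally bounded function $u\ge0$ on $[0,T]\times O$ that is continuous for $t>0$ and has the following properties. It belongs to $C([0,T];L^2_{\rm loc}(O))$. On each cube, $e^{-W}u\in L^2(0,T;H^1_{\rm loc})$. Finally,
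\[
\tfrac{d}{dt}\la u,h\ra+\cE(u,h)\le-\la u^2,h\ra
\]
in the sense of distributions in $t$, for all $h\ge0$ in the form domain with compact support in $O$. A \emph{solution} satisfies this with equality. If $O$ and $T$ are not mentioned, then $O=\R^d$ and $T$ is arbitrary.
\end{definition}

With $m:=e^{2W}\in[e^{-2},e^2]$, a solution satisfies
\begin{equation}\label{eq:w}
m\,\partial_tw=\dv(m\nabla w+bw)-b\cdot\nabla w-(q+mu)w,\qquad w=e^{-W}u,
\end{equation}
so the results of Appendix~\ref{app} apply. By the Harnack inequality, a solution with nonzero initial value is strictly positive for $t>0$. If $u\ge u'$ are solutions, then $u-u'$ is a subsolution, because $u^2-u'^2\ge(u-u')^2$.

The next estimate is of Keller--Osserman type; compare \cite{Bre84}, and \cite{JP23} for planar white noise.

\begin{lemma}[\bf Universal upper bound]\label{lem:KO}
Let $|x'-x|\le3/2$ and let $u$ be a subsolution in $B(x',1)$ on $[0,t]$. Then
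\[
u(t,x')\le C\big(K(x)^2+t^{-1}\big),
\]
where $C$ depends only on $d$. The term $t^{-1}$ can be dropped if $u(0,\cdot)=0$ in $B(x',1)$.
\end{lemma}

\begin{proof}
Use the representation on the cube $Q^3_z$ that defines $K=K(x)$. Put $r=\frac12\min(K^{-1},\sqrt t)$ and $\tilde w(s,y)=r^2w(t+r^2s,x'+ry)$ on $(-4,0]\times B(0,2)$. The rescaled coefficients $rb$ and $r^2q$ are bounded by one, and the absorption term is at least $e^{-3}\tilde w^2$.

Let $0\le\zeta\le1$ be a smooth cutoff that equals one on $(-1,0]\times B(0,1)$ and vanishes near the parabolic boundary. Testing with $\zeta^6\tilde w$ and absorbing the gradient terms gives
\[
\iint\zeta^6\tilde w^3\le C\iint\zeta^4\tilde w^2\le\frac12\iint\zeta^6\tilde w^3+C .
\]
Since $\tilde w$ is also a subsolution of the linear equation, Proposition~\ref{prop:DGNM}(a) gives $\tilde w(0,0)\le C$. If the initial value vanishes, extend $u$ by zero to negative times and take $r=1/(2K)$.
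\end{proof}

\begin{lemma}[\bf Growth in a box]\label{lem:grow}
Let $D$ be a cube, let $u$ be a solution in a neighbourhood of $\hi D$, and let $0<\theta\le M$. If $u(s,\cdot)\ge\theta\varphi_D$, then
\[
u(s+\tau,\cdot)\ge\min\{M,\theta e^{(\lambda(D)-M)\tau}\}\,\varphi_D\qquad\text{for all }\tau\ge0.
\]
\end{lemma}

\begin{proof}
The minimum $c(\tau)$ satisfies $c'\le\lambda(D)c-c^2$. Since $\varphi_D^2\le\varphi_D$, the function $c(\tau)\varphi_D$ is a subsolution in $D$ with zero boundary values. The comparison principle applies.
\end{proof}

For a cube $Q$ and a locally bounded $f\ge0$, let $U_t^Qf$ be the solution in $Q$ with initial value $f$ and zero boundary values. It increases with $f$ and with $Q$. We define
\[
U_tf:=\lim_{n\to\infty}U_t^{Q_0^n}f .
\]
For $n>k$, the difference $U^{Q_0^n}f-U^{Q_0^k}f$ is a subsolution in $Q_0^k$ with zero initial value. By Lemma~\ref{lem:KO}, the approximations are thus locally bounded up to time zero, uniformly in $n$. The H\"older and energy estimates of Proposition~\ref{prop:DGNM}(c) show that $Uf$ is a solution with initial value $f$. By comparison it is the smallest one. Exchanging two suprema shows that $f_k\uparrow f$ implies $U_tf_k\uparrow U_tf$ for $t>0$.

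\section{Harnack Inequality \& the Cost of Travel}\label{sec:harnack}

In this section $u$ is any solution with nonzero initial value. We first prove a Harnack inequality on the unit scale. Its point is that $K$ enters only the error term, and not the constant in front of $|x-y|^2/\sigma$.

\begin{lemma}\label{lem:harnack}
For $\eta\in(0,1)$ there is a deterministic $C_\eta$ such that, for $|x-y|\le1$, $s\ge2$ and $\sigma\in(0,1]$,
\[
\log u(s+\sigma,y)\ge\log u(s,x)-(1+\eta)\frac{|x-y|^2}{4\sigma}-C_\eta\big(1+\sigma K(x)^2\big).
\]
\end{lemma}

\begin{proof}
Write $K=K(x)$ and $r=\kappa\min(K^{-1},\sqrt\sigma)$, where $\kappa\le1/8$ will be chosen small in terms of $\eta$. We work in $B(x,3/2)$ at times $\ge1$. There $g:=q+mu$ satisfies $|g|\le CK^2\le Cr^{-2}$ by Lemma~\ref{lem:KO}, and $|b|\le r^{-1}$. Since $|W|\le1$, it is enough to prove the estimate for $h:=\log w$.

Let $\gamma$ move with constant velocity $v$ from $x$ at time $s+r^2$ to $y$ at time $s+\sigma-r^2$. Define
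\[
\rho(\tau,x'):=\Big(1-\frac{|x'-\gamma(\tau)|^2}{r^2}\Big)_+^2,\quad
Z:=\int m\rho,\quad
A:=\frac1Z\int m\rho\,h,\quad
G^2:=\frac1Z\int m\rho|\nabla h|^2 .
\]
Proposition~\ref{prop:DGNM}(b) gives
\begin{equation}\label{eq:ends}
A(s+r^2)\ge h(s,x)-C,\qquad h(s+\sigma,y)\ge A(s+\sigma-r^2)-C .
\end{equation}
We estimate the derivative of $A$, with the usual justification by time averages:
\[
ZA'=\int m\rho\,\partial_\tau h-\int m\,(v\cdot\nabla\rho)(h-A).
\]
We have $\int|\nabla\rho|^2/\rho\le CZr^{-2}$, and $\int\rho(h-A)^2\le Cr^2ZG^2$ by \eqref{eq:poincare}. Testing \eqref{eq:w} with $\rho/w$ yields
\[
\int m\rho\,\partial_\tau h=\int m\rho|\nabla h|^2-\int m\nabla\rho\cdot\nabla h-\int b\cdot\nabla\rho-\int g\rho
\ \ge\ Z\Big(G^2-\frac{CG}{r}-\frac{C}{r^2}\Big).
\]
In the second term of $ZA'$ write $m=m_0+(m-m_0)$, where $m_0=m(\gamma(\tau))$. On the support of $\rho$ we have $|m-m_0|\le Cr^\alpha m$. Integrate by parts in the term with $m_0$, and apply the Cauchy--Schwarz inequality to both terms. This gives
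\[
\Big|\int m(v\cdot\nabla\rho)(h-A)\Big|\le m_0|v|\int\rho|\nabla h|+Cr^\alpha|v|\int|\nabla\rho|\,|h-A|\le(1+Cr^\alpha)|v|\,ZG .
\]
Minimizing over $G$, we obtain for small $\kappa$
\[
A'\ge-\frac14\Big((1+Cr^\alpha)|v|+\frac Cr\Big)^2-\frac C{r^2}\ge-\Big(1+\frac\eta2\Big)\frac{|v|^2}4-\frac{C_\eta}{r^2}.
\]
Integrate over a time interval of length $\sigma-2r^2\ge(1-2\kappa^2)\sigma$. Together with \eqref{eq:ends} and $\sigma r^{-2}\le\kappa^{-2}(1+\sigma K^2)$, this proves the lemma.
\end{proof}

Apply the lemma in $\lceil\tau\rceil$ equal steps along a segment. For $x,y\in B(0,L_t)$, $s\ge2$ and $\tau\ge\max(1,|x-y|)$, we get the crude bound
\begin{equation}\label{eq:crude}
u(s+\tau,y)\ge u(s,x)\exp\Big(-C\tau\max_{B(0,L_t)}K^2\Big).
\end{equation}
Over distances of order $R$ the maximum of $K$ is too large. We replace it by an average.

\begin{proposition}[\bf Cost of travel]\label{prop:travel}
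Fix $A\ge1$ and $\eta\in(0,1)$. For all large $t$, all $x,y\in B(0,AR)$, $s\ge2$ and $\tau\in[\eta t,t]$,
\[
u(s+\tau,y)\ge u(s,x)\exp\Big(-\frac{|x-y|^2}{4\tau}-\eta\,ta\Big).
\]
\end{proposition}

\begin{proof}
Let $\eta'\in(0,1)$, and let $p$ be a uniform random point of $B(\frac{x+y}2,\eta'R)$. Put $n=\lceil(A+1)R\rceil$ and $\sigma=\tau/(2n)$, and let
\[
x_j=x+\tfrac jn(p-x),\qquad y_j=y+\tfrac jn(p-y).
\]
Apply Lemma~\ref{lem:harnack} with parameter $\eta'$ along $x_0,\dots,x_n=y_n,\dots,y_0$. Since $R^2=t^2a$, the quadratic terms add up to
\[
(1+\eta')\frac{|p-x|^2+|p-y|^2}{2\tau}\le(1+\eta')\Big(\frac{|x-y|^2}{4\tau}+\frac{\eta'^2R^2}\tau\Big)\le\frac{|x-y|^2}{4\tau}+\frac\eta2\,ta ,
\]
provided $\eta'$ is small in terms of $A$ and $\eta$. The error terms add up to at most
\[
C_{\eta'}\Big(2n+K(x)^2+\sigma\sum_{j=1}^n\big(K(x_j)^2+K(y_j)^2\big)\Big).
\]
Each of $x_j$ and $y_j$ is uniform on a ball of radius $\eta'Rj/n$ contained in $B(0,(A+1)R)$. By Jensen's inequality and Lemma~\ref{lem:geom}(iv), the means of $K(x_j)^2$ and $K(y_j)^2$ are at most $C\big((n/j)^d(\log t)^2\big)^{1/8}$. As $d<8$, the sum over $j$ has mean at most $Cn(\log t)^{1/4}$. So for some $p$ the total error is at most $C(R+t+t(\log t)^{1/4})$. This is $o(ta)$, because $a\ge c\log t$.
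\end{proof}

\section{Asymptotic Bounds for the Fisher--KPP Equation}\label{sec:bounds}

We now prove the two bounds on which both theorems rest, and deduce the uniqueness statements of Theorem~\ref{thm:front}.

\subsection{Lower bound on the solution}
The population travels to a high box near the target, grows there, and then covers the short remaining distance.

\begin{proposition}\label{prop:lower}
Fix $A,M\ge1$ and $\ep\in(0,1)$. There is $\delta>0$ such that the following holds for all large $t$. Let $u$ be a solution, let $x,y\in B(0,AR)$ and $\beta\ge0$, and suppose that $u(2,x)\ge e^{-\beta ta}$. Then for every $s$ with $(\beta+|x-y|/R+\ep)t\le s\le t$,
\[
u(s,y)\ge\exp(-t^{1-\delta})\qquad\text{and}\qquad\sup_{B(y,t^{1-\delta})}u(s,\cdot)\ge M .
\]
\end{proposition}

\begin{proof}
Put $\varrho=|x-y|/R$. We may assume $\beta+\varrho\le1$. Let $\eta=\ep/16$. By Lemma~\ref{lem:geom}(ii) there is $z$ with $|z-y|\le t^{1-\delta_1}$ and $\Lambda_z\ge(1-\eta)a$, where $\delta_1=\delta_1(\eta)$.

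Let $\tau=t\max(\varrho/2,\eta)$. For $y'\in Q_z$ we have $|x-y'|^2/(4\tau)\le\varrho ta/2+o(ta)$. Proposition~\ref{prop:travel}, applied with $A+1$ and $\eta/2$, gives
\[
\inf_{Q_z}u(2+\tau,\cdot)\ge\exp\big(-(\beta+\varrho/2+\eta)ta\big).
\]
For large $t$ we have $\Lambda_z-M\ge(1-2\eta)a$. By Lemma~\ref{lem:grow}, $u(s',\cdot)\ge M\varphi_{Q_z}$ for all $s'\ge s_0$, where
\[
s_0:=2+\tau+\frac{\beta+\varrho/2+2\eta}{1-2\eta}\,t\le(\beta+\varrho+8\eta)t .
\]
Thus $u(s',y_*)\ge M$ for all $s'\ge s_0$, where $y_*$ is a maximum point of $\varphi_{Q_z}$. This proves the second assertion for any $\delta<\delta_1$.

Let $\tau'=2t^{1-\delta_1}$. Then $s-\tau'\ge s_0$ for large $t$. Apply \eqref{eq:crude} from $(s-\tau',y_*)$ to $(s,y)$, using $K\le t^{\delta_1/4}$. We get $u(s,y)\ge\exp(-Ct^{1-\delta_1/2})$, so $\delta=\delta_1/4$ works.
\end{proof}

\subsection{Upper bound on the solution}
A weight with constant slope would give only the speed $2\sqrt a$. We gain the factor two because the high boxes occupy a negligible part of any path.

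\begin{proposition}\label{prop:upper}
Fix $A,\gamma\ge1$ and $\ep>0$. The following holds for all large $t$. Let $|y|\le AR$, $R\le r\le AR$ and $0<s\le t$. Let $u$ be a subsolution in $B(y,r+2)$ on $[0,s]$ whose initial value vanishes on $\{x:|x-y|\ge r-2\}$. Then
\[
u(s,y)\le(1+s^{-1})\,e^{(\gamma+\ep)ta}\Big(\big\|e^{-\sqrt{\gamma a}\,|\cdot-y|}u(0,\cdot)\big\|_{L^2(B(y,r))}+e^{-\sqrt{\gamma a}\,r}\Big).
\]
\end{proposition}

\begin{proof}
Let $\eta>0$ be small. Take $N$ from Lemma~\ref{lem:geom} and fix an integer $\ell\ge2\sqrt d\,N/\eta$. Let $\mathcal B$ be the union of the open cubes $Q_z$ with $\Lambda_z>\eta a$. Define $\mathsf d(x)$ as the infimum, over polygonal paths from $y$ to $x$, of the length of the part of the path outside $\mathcal B$. Then $\mathsf d$ is $1$-Lipschitz, and $\nabla\mathsf d=0$ on $\mathcal B$. We claim that
\begin{equation}\label{eq:dist}
\mathsf d(x)\ge(1-\eta)|x-y|-\ell\qquad\text{for }x\in B(y,r).
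\end{equation}
Given a path, let $p_0=y$ and let $p_{j+1}$ be its first exit point from $B(p_j,\ell)$ after $p_j$. At least $\lfloor|x-y|/\ell\rfloor$ such crossings occur. During each one, $|\cdot-p_j|$ takes all values in $[0,\ell]$. By Lemma~\ref{lem:geom}(iii), the values taken on $\mathcal B$ form a set of measure at most $2\sqrt d\,N\le\eta\ell$. So each of these crossings has length at least $(1-\eta)\ell$ outside $\mathcal B$, and \eqref{eq:dist} follows.

Put $\rho=-\sqrt{\gamma a}\,\mathsf d$. Outside $\mathcal B$ we have $\Lambda\le C_0+\eta a$ and $|\nabla\rho|^2\le\gamma a$. On $\mathcal B\cap B(y,r)$ we have $\Lambda\le C_0+(1+\eta)a$ and $\nabla\rho=0$. Hence
\[
\Lambda+|\nabla\rho|^2\le\nu:=(\gamma+2\eta)a\qquad\text{a.e.\ on }B(y,r).
\]
Let $\chi(x)=\min\{1,(r-|x-y|)_+\}$, $g=\chi e^\rho$ and $\Sigma=B(y,r)\setminus B(y,r-1)$. Test the equation with $g^2u$ and use \eqref{eq:ibp} and \eqref{eq:IMS}:
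\[
\frac12\frac{d}{d\tau}\|gu\|_2^2\le\int\Lambda g^2u^2+\int|\nabla g|^2u^2\le\nu\|gu\|_2^2+C\sqrt a\int_\Sigma e^{2\rho}u^2 .
\]
On $\Sigma$ we have $u\le CK^2\le t$ at all times, by Lemmas~\ref{lem:KO} and~\ref{lem:geom}(iv). Gronwall's inequality and \eqref{eq:dist} give, for $\tau\le s$,
\[
\|gu(\tau)\|_2\le t^Ce^{\nu t+\sqrt{\gamma a}(\eta r+\ell+1)}\Big(\big\|e^{-\sqrt{\gamma a}|\cdot-y|}u(0)\big\|_{L^2(B(y,r))}+e^{-\sqrt{\gamma a}\,r}\Big).
\]
On $B(y,1)$ we have $g\ge e^{-\sqrt{\gamma a}}$. Proposition~\ref{prop:DGNM}(a), with radius $\frac12\min(K(y)^{-1},\sqrt s)$, therefore gives
\[
u(s,y)\le Ct(1+s^{-1})e^{\sqrt{\gamma a}}\sup_{\tau\le s}\|gu(\tau)\|_2 .
\]
Since $\sqrt a\,r\le A\,ta$, it remains to choose $\eta$ with $(2+A\sqrt\gamma)\eta<\ep$.
\end{proof}

\subsection{Uniqueness and the equilibrium}\label{sec:equil}
Let $u$ be a solution with initial value $f$. Then $u-Uf$ is a subsolution with zero initial value. Proposition~\ref{prop:upper} with $\gamma=1$, $\ep=\frac12$ and $r=2R$ bounds its value at a fixed point $(s,y)$ by $(1+s^{-1})e^{-ta/2}$ for all large $t$. Hence $u=Uf$. This proves the uniqueness of solutions, and it shows that $U_{t+s}=U_tU_s$.

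Next we construct two equilibria. By Lemma~\ref{lem:KO}, the function $\hi u(t):=\sup_{k\in\N}U_tk$ satisfies
\begin{equation}\label{eq:ubar}
\hi u(t,x)\le C\big(K(x)^2+t^{-1}\big).
\end{equation}
It dominates every solution, so $\hi u(t+s)=\sup_kU_tU_sk\le\hi u(t)$. By Proposition~\ref{prop:DGNM}(c), $\hi u(t)$ decreases locally uniformly to a time-independent solution $\hi u_\infty$, which is the largest one.

Call a cube $Q=Q_z^n$ \emph{fertile} if $\lambda(Q)\ge1$. By Lemma~\ref{lem:geom}(ii), $Q_z^n$ is fertile for each $z$ and all large $n$. For fertile $Q$ the function $\frac12\varphi_Q$ is a time-independent subsolution. Hence
\[
u_{Q,T}:=U_T^Q(\tfrac12\varphi_Q)
\]
increases, as $T\to\infty$, to a positive time-independent solution $u_Q$ in $Q$. Let $u$ be a solution near $\hi Q$, and let $\theta\le\frac12$. Lemma~\ref{lem:grow} with $M=\frac12$, followed by comparison, shows that
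\begin{equation}\label{eq:relax}
\inf_Qu(s,\cdot)\ge\theta\quad\Longrightarrow\quad u(t,\cdot)\ge u_{Q,T}\ \text{ for all }t\ge s+2\log(1/\theta)+T .
\end{equation}
In particular, $u_Q\le u_{Q'}$ when $\hi Q\subset Q'$, and every positive time-independent solution on $\R^d$ dominates $u_Q$. So $\lo u:=\sup_Qu_Q=\lim_nu_{Q_0^n}$ is the smallest positive time-independent solution.

\begin{proposition}\label{prop:equil}
Almost surely $\lo u=\hi u_\infty=:u_*$. Consequently, $U_tf\to u_*$ locally uniformly whenever $f$ is not almost everywhere zero.
\end{proposition}

\begin{proof}
Write $u_1=\lo u$, $u_2=\hi u_\infty$ and $w_i=e^{-W}u_i$. The vector field
\[
j:=m(w_2\nabla w_1-w_1\nabla w_2)=-u_1^2\nabla(u_2/u_1)
\]
does not depend on the choice of $W$. By \eqref{eq:ubar} and the energy estimate, $\int_{Q_z}|j|\le CK_z^5$.

Let $0\le\chi\le1$ equal one on $Q_0^n$, vanish outside $Q_0^{2n}$, and satisfy $|\nabla\chi|\le C/n$. Test the equation for $u_1$ with $\chi u_2$ and the equation for $u_2$ with $\chi u_1$, and subtract. The terms with $b$ and $q$ cancel, leaving
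\[
\int\chi\,u_1u_2(u_2-u_1)=\int j\cdot\nabla\chi .
\]
The expectation of the right side is $O(n^{d-1})$. The pair $(u_1,u_2)$ is stationary under $\Z^d$-shifts, so the expectation of the left side is at least $n^d\,\E\int_{[0,1]^d}u_1u_2(u_2-u_1)$. This last expectation must vanish, and hence $u_1=u_2$.

Finally, $U_1f>0$ everywhere. So \eqref{eq:relax} gives $\liminf_tU_tf\ge\lo u$, while $U_tf\le\hi u(t)$. Local uniformity follows from the H\"older estimate.
\end{proof}

\section{Accelerating Front: Proof of Theorem~\ref{thm:front}}\label{sec:front}

Existence and uniqueness were proved in Sections~\ref{sec:local} and~\ref{sec:equil}. Let $u_0$ be as in the theorem, and fix a small $\ep>0$. Since $u(2,0)>0$, we have $u(2,0)\ge e^{-\ep ta}$ for large $t$.

\subsection{Proof of the lower bound in Theorem~\ref{thm:front}}
Apply Proposition~\ref{prop:lower} with $x=0$ and $\beta=\ep$; we may assume $M\ge1$. For all large $t$,
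\begin{equation}\label{eq:inside}
u(s,x)\ge\exp(-t^{1-\delta})\qquad\text{whenever }(|x|/R+2\ep)t\le s\le t .
\end{equation}
Moreover, every point of $B(0,(1-2\ep)R)$ is within distance $t^{1-\delta}$ of the set $\{u(t,\cdot)\ge M\}$. This is one half of \eqref{eq:level}.

We turn to \eqref{eq:profile}, and put $\varrho=|y|$. For $\varrho\le1-3\ep$ the lower bound is \eqref{eq:inside}. For $\varrho\ge2$ it follows from Proposition~\ref{prop:travel}, applied from $(2,0)$ to $(t,Ry)$.

In the remaining range put $\varrho'=\min(2-\varrho,1-3\ep)$. Use \eqref{eq:inside} at the point $\varrho'Ry/\varrho$ and the time $(\varrho'+2\ep)t$. Then apply Proposition~\ref{prop:travel} over the remaining time, which is at least $\ep t$. This gives
\[
\frac{\log u(t,Ry)}{ta}\ge-\frac{(\varrho-\varrho')^2}{4(1-\varrho'-2\ep)}-2\ep .
\]
If $\varrho\ge1+3\ep$, the fraction equals $(\varrho-1)^2/(\varrho-1-2\ep)$, which is at most $\varrho-1+6\ep$. If $|\varrho-1|<3\ep$, it is at most $9\ep$. So the right side is at least $-J(\varrho)-11\ep$.

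\subsection{Proof of the upper bound in Theorem~\ref{thm:front}}
Let $|x|\ge(1+\ep)R(t)$, and define $t'\ge t$ by $|x|=(1+\ep)R(t')$. Apply Proposition~\ref{prop:upper} at scale $t'$, centred at $x$, with $s=t$, $\gamma=1$, accuracy $\ep/4$ and $r=(1+\ep/2)R(t')$. The initial value vanishes on $B(x,r+2)$. So for large $t$,
\begin{equation}\label{eq:outside}
u(t,x)\le2e^{-\ep t'a(t')/4}\le e^{-|x|}\qquad\text{for all }|x|\ge(1+\ep)R(t).
\end{equation}
This completes the proof of \eqref{eq:level}.

Now let $|y|\le A$ and fix $\gamma\ge1$. Proposition~\ref{prop:upper}, centred at $Ry$ with $r=(A+1)R$, gives
\[
\log u(t,Ry)\le(\gamma-\sqrt\gamma\,|y|+2\ep)\,ta
\]
for large $t$, uniformly in $y$. The infimum of $\gamma-\sqrt\gamma\,|y|$ over $\gamma\ge1$ equals $1-|y|$ for $|y|\le2$, and $-|y|^2/4$ for $|y|\ge2$. Finitely many values of $\gamma$ attain it up to $\ep$ for all $|y|\le A$. Also $u(t,Ry)\le t$, by Lemmas~\ref{lem:KO} and~\ref{lem:geom}(iv). Together these bounds prove \eqref{eq:profile}.

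\subsection{Convergence behind the front}
It remains to prove \eqref{eq:L1}. Fix integers $n,T\ge1$. Let $g_z:=u_{Q_z^n,T}$ if $Q_z^n$ is fertile, and $g_z:=0$ otherwise. Put
\[
\Xi_z:=\int_{z+[0,1)^d}\big(\hi u(T,x)-g_z(x)\big)\,dx .
\]
This field is stationary and ergodic, and it is integrable by \eqref{eq:ubar}. By Proposition~\ref{prop:equil} and dominated convergence, $\E\,\Xi_0\to0$ when first $T\to\infty$ and then $n\to\infty$.

For large $t$ and $|z|\le(1-4\ep)R$, \eqref{eq:inside} gives $u((1-\ep)t,\cdot)\ge\exp(-t^{1-\delta})$ on $Q_z^n$. Since $2t^{1-\delta}+T\le\ep t$, \eqref{eq:relax} shows that $g_z\le u(t,\cdot)\le\hi u(T,\cdot)$. The same two bounds hold for $u_*$. So the integral of $|u(t,\cdot)-u_*|$ over $z+[0,1)^d$ is at most $\Xi_z$.

On the shell $(1-5\ep)R\le|x|\le(1+\ep)R$, bound the integrand in \eqref{eq:L1} by the stationary field $\hi u(1,\cdot)$. Outside the shell use \eqref{eq:outside}. By the spatial ergodic theorem, the $\limsup$ of the left side of \eqref{eq:L1} is at most $C(\E\,\Xi_0+\ep)$. Let $T\to\infty$, then $n\to\infty$, then $\ep\to0$. \qed

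\section{Rough Super-Brownian Motion: Proof of Theorem~\ref{thm:sbm}}\label{sec:sbm}

We will often use that a random variable $Y\ge0$ with $\bE e^{-Y}=e^{-c}$ satisfies
\begin{equation}\label{eq:markov}
\bP(Y\ge1)\le2c,\qquad\bP(Y\le1)\le e^{1-c}.
\end{equation}

\subsection{Construction of the process}
We first work in a cube $Q$ containing $\supp X_0$, and use an $h$-transform as in \cite{EP99}. Take a cube $Q'\supset\hi Q$ and put $\psi=\varphi_{Q'}$. This function is continuous and bounded away from zero on $Q$. By \eqref{eq:ibp},
\[
\cE(\psi g,\psi g)=\int\psi^2|\nabla g|^2-\lambda(Q')\int\psi^2g^2,\qquad g\in C_c^\infty(Q).
\]
The functions $\psi g$ form a core. Indeed, for $h\in C_c^\infty(Q)$ we can approximate $e^Wh/\psi\in H_0^1(Q)$ by smooth functions and use the displayed identity. Hence $\psi^{-1}H_Q\psi=\mathcal L+\lambda(Q')$, where $\mathcal L=\psi^{-2}\dv(\psi^2\nabla\,\cdot)$ generates a uniformly elliptic diffusion killed on $\partial Q$.

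The equation $\partial_tg=\mathcal Lg+\lambda(Q')g-\psi g^2$ has bounded coefficients. It is therefore the log-Laplace equation of a classical superprocess \cite{Dyn91}, \cite[Chapter~2]{Li11}. Start that process from $\psi X_0$ and divide it by $\psi$. The resulting random measure $X_t^Q$ satisfies \eqref{eq:Laplace} with $U^Q$ in place of $U$.

Let $0\le f\in C_c(\R^d)$. Proposition~\ref{prop:upper} with $\gamma=1$, $\ep=\frac12$ and $r=2R(t')$ gives, for fixed $t$ and all large $t'$,
\[
\la X_0,U_t(\theta f)\ra\le C\big(\theta e^{3t'a(t')/2}+e^{-t'a(t')/2}\big).
\]
So the left side tends to zero as $\theta\to0$. By \eqref{eq:markov} and $U^Q\le U$, the measures $X_t^{Q_0^n}$ are tight in the vague topology. Their Laplace functionals converge. Hence they converge in law to a random measure $X_t$ that satisfies \eqref{eq:Laplace}; see \cite[Chapter~4]{Kal17}. By monotone convergence, \eqref{eq:Laplace} holds for all locally bounded lower semicontinuous $f\ge0$.

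Let $\ep\in(0,1)$ and $O_t:=\{x:|x|>(1+\ep)R(t)\}$. Apply Proposition~\ref{prop:upper} at the points of $\supp X_0$, with $\gamma=1$, accuracy $\ep/4$ and $r=(1+\ep/2)R$. For large $t$ and $0<s\le t$,
\begin{equation}\label{eq:escape}
\bP\big(X_s(O_t)>0\big)\le\sup_{k\in\N}\la X_0,U_s(k\1_{O_t})\ra\le(1+s^{-1})X_0(\R^d)\,e^{-\ep ta/4}.
\end{equation}
Letting $t\to\infty$ shows that $X_s$ has compact support. The identity $U_{t+s}=U_tU_s$ is the Chapman--Kolmogorov equation for these laws, and Kolmogorov's extension theorem provides the Markov process.

Finally, $\bP(X_t=0)=e^{-\la X_0,\hi u(t)\ra}$, and the zero measure is absorbing. Proposition~\ref{prop:equil} gives $\bP(S)=1-e^{-\la X_0,u_*\ra}$.

\subsection{Proof of the upper bound in Theorem~\ref{thm:sbm}}
Let $0<s_1<\dots<s_j=n$ and $f=k\1_{O_n}$. By the Markov property,
\[
\bE\,e^{-\sum_i\la X_{s_i},f\ra}=e^{-\la X_0,v(n)\ra},\qquad
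v(n)=U_{s_1}\big(f+U_{s_2-s_1}(f+\cdots+U_{s_j-s_{j-1}}f)\big).
\]
Here $v$ starts from $f$, evolves by \eqref{eq:KPP}, and is increased by $f$ at finitely many times. In $B(0,(1+\ep)R(n))$ it is a solution on $[0,n]$ with zero initial value. As in \eqref{eq:escape}, we obtain a bound that does not depend on $k$ or on the times $s_i$:
\[
\bP\big(X_s(O_n)>0\text{ for some rational }s\le n\big)\le2X_0(\R^d)\,e^{-\ep na(n)/4}.
\]
The Borel--Cantelli lemma proves \eqref{eq:range}, since $\ep$ is arbitrary and $R(n+1)/R(n)\to1$.

From now on $a=a(n)$ and $R=R(n)$. For $x\in\frac14\Z^d$ with $|x|\le2R$, let
\[
f=\exp\big(-(1-|x|/R+\ep)na\big)\1_{B(x,2)} .
\]
Proposition~\ref{prop:upper} with $\gamma=1$, accuracy $\ep/2$ and $r=3R$ gives $U_nf\le e^{-\ep na/4}$ on $\supp X_0$ for large $n$. By \eqref{eq:markov} and a union bound over $x$ and $n$, almost surely $\la X_n,f\ra<1$ for all large $n$ and all such $x$. Every unit ball centred in $B(0,3R/2)$ lies in one of the balls $B(x,2)$. Together with \eqref{eq:range}, this proves the upper bounds in \eqref{eq:mass}.

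\subsection{Proof of the lower bound in Theorem~\ref{thm:sbm}}
Fix a fertile cube $Q$ and put $Y_n:=\la X_n,\varphi_Q\ra$. We first show that
\begin{equation}\label{eq:geometric}
\liminf_{n\to\infty}\,(2/3)^nY_n>0\qquad\bP\text{-a.s.\ on }S .
\end{equation}
By Proposition~\ref{prop:equil},
\[
\bE\big[e^{-Y_n};X_n\ne0\big]=e^{-\la X_0,U_n\varphi_Q\ra}-e^{-\la X_0,\hi u(n)\ra}\longrightarrow0 .
\]
Hence $\bP(S\cap\{Y_n<k\})\to0$ for each $k$. Lemma~\ref{lem:grow} with $M=\frac14$ gives $U_1(\varphi_Q/10)\ge\varphi_Q/5$. Therefore
\[
\bP\big(Y_{n+1}\le\tfrac32Y_n\,\big|\,X_n\big)\le e^{3Y_n/20}\,\bE\big[e^{-Y_{n+1}/10}\,\big|\,X_n\big]\le e^{-Y_n/20}.
\]
Given $Y_n\ge k$, the probability that some later step fails to multiply $Y$ by at least $3/2$ is thus at most $\sum_{j\ge0}\exp(-k(3/2)^j/20)$. Letting $n\to\infty$ and then $k\to\infty$ proves \eqref{eq:geometric}.

Now let $x\in\frac14\Z^d$ with $|x|\le(1-\ep)R+1$. Put
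\[
\beta=1-|x|/R-\ep/2,\qquad f=e^{-\beta na}\1_{B(x,1/2)},\qquad u=Uf .
\]
Note that $\beta>0$ for large $n$. The cube $D$ of side $\frac12$ centred at $x$ lies in $B(x,\frac12)$. Inserting a fixed test function in \eqref{eq:form} shows that $\lambda(D)\ge-CK(x)$. By Lemma~\ref{lem:grow} with $M=1$ and Lemma~\ref{lem:geom}(iv), there is $x'\in D$ with $u(2,x')\ge e^{-(\beta+\ep/16)na}$.

Proposition~\ref{prop:lower} with accuracy $\ep/16$ now gives $u((1-\ep/4)n,\cdot)\ge\exp(-n^{1-\delta})$ on $Q$. Let $k=\lfloor\sqrt n\rfloor$. For large $n$, uniformly in $x$, Lemma~\ref{lem:grow} yields $U_{n-k}f\ge\frac12\varphi_Q$. By the Markov property at time $k$ and \eqref{eq:markov},
\[
\bP\big(\la X_n,f\ra\le1,\ Y_k\ge n\big)\le e^{1-n/2}.
\]
This bound is summable over $x$ and $n$. By \eqref{eq:geometric}, almost surely on $S$ we have $Y_k\ge n$ for all large $n$. So, almost surely on $S$, for all large $n$ and all such $x$,
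\[
\log X_n\big(B(x,\tfrac12)\big)\ge\big(1-|x|/R-\ep/2\big)na .
\]
Every unit ball centred at a point of norm at most $(1-\ep)R$ contains one of these balls. Since $\ep$ can be decreased at will, the lower bounds in \eqref{eq:mass} follow. The convergence of the support is a consequence of \eqref{eq:range} and \eqref{eq:mass}. \qed

\appendix

\section{Parabolic Equations in Divergence Form}\label{app}

We recall the classical facts used above. They are due to Moser \cite{Mos64} and Aronson and Serrin \cite{AS67}; see \cite{SC92} for the version with a weight in front of the time derivative. Consider weak solutions of
\begin{equation}\label{eq:lin}
m\,\partial_tw=\dv(m\nabla w+bw)-b\cdot\nabla w-gw,
\end{equation}
where $m=m(x)\in[e^{-2},e^2]$, $|b|\le r^{-1}$ and $|g|\le C_1r^{-2}$. The coefficient $g$ may depend on time.

\begin{proposition}\label{prop:DGNM}
The constants below depend only on $d$ and $C_1$.
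\begin{enumerate}
\item[(a)] A nonnegative subsolution of \eqref{eq:lin} in $\mathcal C=(s-r^2,s]\times B(x,r)$ is bounded by $C\big(r^{-d-2}\iint_{\mathcal C}w^2\big)^{1/2}$ on $(s-r^2/4,s]\times B(x,r/2)$.
\item[(b)] A nonnegative solution in $(s-r^2,s+r^2]\times B(x,2r)$ satisfies
\[
\sup_{B(x,r)}w(s,\cdot)\le C\inf_{B(x,r)}w(s+r^2,\cdot).
\]
\item[(c)] Bounded solutions satisfy interior H\"older estimates, and the energy estimate
\[
\int_{s_1}^{s_2}\!\!\int_{B(x,r/2)}|\nabla w|^2\le C\big(r^d+(s_2-s_1)r^{d-2}\big)\sup_{[s_1,s_2]\times B(x,r)}w^2 .
\]
With zero boundary values on a cube, solutions are continuous up to the boundary for positive times.
\end{enumerate}
\end{proposition}

On a cube, the Dirichlet problem for \eqref{eq:lin} with bounded initial value has a unique weak solution, which is bounded on finite time intervals. The same is true for \eqref{eq:w} with bounded nonnegative initial value, since the nonlinear term is monotone and absorbing. The comparison principle follows by testing with the positive part of a difference and applying Gronwall's inequality. Applied to $e^{\lambda(D)t}e^{-W}\varphi_D$, the proposition shows that the principal eigenfunction is continuous and strictly positive in $D$, and hence that $\lambda(D)$ is simple.

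We also use Moser's weighted Poincar\'e inequality \cite{Mos64}. If $\rho(x')=(1-|x'-x|^2/r^2)_+^2$ and $A$ is the mean of $h$ with respect to $m\rho\,dx'$, then
\begin{equation}\label{eq:poincare}
\int\rho\,(h-A)^2\le Cr^2\int\rho\,|\nabla h|^2 .
\end{equation}

\begin{thebibliography}{KPvZ22}

\bibitem[Agm82]{Agm82} S.~Agmon. \emph{Lectures on exponential decay of solutions of second-order elliptic equations}. Princeton University Press, 1982.

\bibitem[AS67]{AS67} D.~G. Aronson and J.~Serrin. Local behavior of solutions of quasilinear parabolic equations. \emph{Arch. Rational Mech. Anal.}, 25, 1967.

\bibitem[BN12]{BN12} H.~Berestycki and G.~Nadin. Spreading speeds for one-dimensional monostable reaction-diffusion equations. \emph{J. Math. Phys.}, 53, 2012.

\bibitem[Bre84]{Bre84} H.~Brezis. Semilinear equations in $\R^N$ without condition at infinity. \emph{Appl. Math. Optim.}, 12, 1984.

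\bibitem[\v CD20]{CD20} J.~\v Cern\'y and A.~Drewitz. Quenched invariance principles for the maximal particle in branching random walk in random environment and the parabolic Anderson model. \emph{Ann. Probab.}, 48, 2020.

\bibitem[CvZ21]{CvZ21} K.~Chouk and W.~van Zuijlen. Asymptotics of the eigenvalues of the Anderson Hamiltonian with white noise potential in two dimensions. \emph{Ann. Probab.}, 49, 2021.

\bibitem[Dav87]{Dav87} E.~B. Davies. Explicit constants for Gaussian upper bounds on heat kernels. \emph{Amer. J. Math.}, 109, 1987.

\bibitem[DS22]{DS22} A.~Drewitz and L.~Schmitz. Invariance principles and log-distance of F-KPP fronts in a random medium. \emph{Arch. Ration. Mech. Anal.}, 246, 2022.

\bibitem[Dyn91]{Dyn91} E.~B. Dynkin. Branching particle systems and superprocesses. \emph{Ann. Probab.}, 19, 1991.

\bibitem[EP99]{EP99} J.~Engl\"ander and R.~G. Pinsky. On the construction and support properties of measure-valued diffusions on $D\subseteq\R^d$ with spatially dependent branching. \emph{Ann. Probab.}, 27, 1999.

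\bibitem[Fis37]{Fis37} R.~A. Fisher. The wave of advance of advantageous genes. \emph{Ann. Eugenics}, 7, 1937.

\bibitem[GF79]{GF79} J.~G\"artner and M.~I. Freidlin. On the propagation of concentration waves in periodic and random media. \emph{Soviet Math. Dokl.}, 20, 1979.

\bibitem[GY23]{GY23} P.~Ghosal and J.~Yi. Fractal geometry of the PAM in 2D and 3D with white noise potential. arXiv:2303.16063, 2023.

\bibitem[HL15]{HL15} M.~Hairer and C.~Labb\'e. A simple construction of the continuum parabolic Anderson model on $\R^2$. \emph{Electron. Commun. Probab.}, 20, 2015.

\bibitem[HL18]{HL18} M.~Hairer and C.~Labb\'e. Multiplicative stochastic heat equations on the whole space. \emph{J. Eur. Math. Soc.}, 20, 2018.

\bibitem[HsL23]{HsL23} Y.-S. Hsu and C.~Labb\'e. Asymptotic of the smallest eigenvalues of the continuous Anderson Hamiltonian in $d\le3$. \emph{Stoch. Partial Differ. Equ. Anal. Comput.}, 11, 2023. arXiv:2108.12230.

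\bibitem[JP23]{JP23} R.~Jin and N.~Perkowski. The compact support property of rough super Brownian motion on $\R^2$. arXiv:2309.08122, 2023.

\bibitem[Kal17]{Kal17} O.~Kallenberg. \emph{Random measures, theory and applications}. Springer, 2017.

\bibitem[KPP37]{KPP37} A.~N. Kolmogorov, I.~G. Petrovskii and N.~S. Piskunov. A study of the diffusion equation with increase in the amount of substance, and its application to a biological problem. \emph{Bull. Moscow Univ. Math. Mech.}, 1, 1937.

\bibitem[KPvZ22]{KPvZ22} W.~K\"onig, N.~Perkowski and W.~van Zuijlen. Longtime asymptotics of the two-dimensional parabolic Anderson model with white-noise potential. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 58, 2022.

\bibitem[KR23]{KR23} A.~Klimek and T.~C. Rosati. The spatial $\Lambda$-Fleming--Viot process in a random environment. \emph{Ann. Appl. Probab.}, 33, 2023.

\bibitem[Lab19]{Lab19} C.~Labb\'e. The continuous Anderson Hamiltonian in $d\le3$. \emph{J. Funct. Anal.}, 277, 2019.

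\bibitem[Li11]{Li11} Z.~Li. \emph{Measure-valued branching Markov processes}. Springer, 2011.

\bibitem[LS05]{LS05} P.-L. Lions and P.~E. Souganidis. Homogenization of ``viscous'' Hamilton--Jacobi equations in stationary ergodic media. \emph{Comm. Partial Differential Equations}, 30, 2005.

\bibitem[LY86]{LY86} P.~Li and S.-T. Yau. On the parabolic kernel of the Schr\"odinger operator. \emph{Acta Math.}, 156, 1986.

\bibitem[Mos64]{Mos64} J.~Moser. A Harnack inequality for parabolic differential equations. \emph{Comm. Pure Appl. Math.}, 17, 1964.

\bibitem[MvZ22]{MvZ22} T.~Matsuda and W.~van Zuijlen. Anderson Hamiltonians with singular potentials. arXiv:2211.01199, 2022.

\bibitem[OR16]{OR16} M.~Ortgiese and M.~I. Roberts. Intermittency for branching random walk in Pareto environment. \emph{Ann. Probab.}, 44, 2016.

\bibitem[PR21]{PR21} N.~Perkowski and T.~Rosati. A rough super-Brownian motion. \emph{Ann. Probab.}, 49, 2021.

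\bibitem[SC92]{SC92} L.~Saloff-Coste. Uniformly elliptic operators on Riemannian manifolds. \emph{J. Differential Geom.}, 36, 1992.

\bibitem[Szn98]{Szn98} A.-S. Sznitman. \emph{Brownian motion, obstacles and random media}. Springer, 1998.

\end{thebibliography}

\end{document}
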